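\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\ev}{\mathrm{ev}}

\title{The dimension of a quasisphere is less than $n-1+k^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that for every $n\ge2$ and $K>1$, the image of the unit sphere under a $K$-quasiconformal mapping of $\R^n$ has Minkowski dimension strictly less than $n-1+k^2$, where $k=(K-1)/(K+1)$. This carries over to space both Smirnov's bound for quasicircles and Ivrii's theorem that the bound is not attained. The excess $k^2$ has the right order. We also show that a square Dini condition on the dilatation makes a quasisphere rectifiable. The proof uses no complex analysis: it is an integration by parts along the straight-line homotopy from the identity to a quasiconformal reflection.
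\end{abstract}

\section{Introduction}

A homeomorphism $f\in W^{1,n}_{\rm loc}(\R^n,\R^n)$ is {\em $K$-quasiconformal} if $|Df|^n\le K\det Df$ almost everywhere, where $|\cdot|$ is the operator norm. In this case, $f(\mathbb S^{n-1})$ is called a {\em $K$-quasisphere}. We write $k=(K-1)/(K+1)$ and let $D_n(k)$ be the supremum of the upper Minkowski dimensions of $K$-quasispheres in $\R^n$. Upper bounds for $D_n(k)$ also apply to Hausdorff dimension.

In the plane, the theory developed in three steps. Becker and Pommerenke \cite{BP} found that $D_2(k)-1$ is comparable to $k^2$. Smirnov \cite{Sm} proved the inequality $D_2(k)\le1+k^2$, which had been proposed by Astala \cite{As}. Finally, Ivrii \cite{Iv}, building on \cite{AIPP}, showed that $D_2(k)=1+\Sigma^2k^2+o(k^2)$, where $\Sigma^2<1$ by a theorem of Hedenmalm \cite{He}. According to an observation of Prause reported in \cite{Iv}, it follows that $D_2(k)<1+k^2$ for all $0<k<1$.

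These arguments depend on conformal maps and holomorphic motions, which are not available for $n\ge3$. In space, Mattila and Vuorinen \cite{MV} showed that $D_n(k)\to n-1$ as $k\to0$, and Prause \cite{Pr} obtained
$$D_n(k)\le n-1+\mathcal O\bigl(k^2\log^2(1/k)\bigr),\qquad k\to0.$$
For general $k$, one has the estimates which follow from Gehring's higher integrability theorem \cite{Ge}, see the survey \cite{Ty}. They treat the sphere as an arbitrary set of dimension $n-1$. Even with the optimal Sobolev exponent $nK/(K-1)$, which has been announced for even $n$ in \cite{A+}, they give nothing below $n-1+k$. Our main result is:

\begin{theorem}\label{main}
For every $n\ge2$ and $0<k<1$,
$$D_n(k)<n-1+k^2.$$
More precisely, given $k_0<1$, there is an $\varepsilon=\varepsilon(n,k_0)>0$ such that
$$D_n(k)\le n-1+(1-\varepsilon)k^2,\qquad 0<k\le k_0.$$
\end{theorem}

For $n=2$, we get a real-variable proof of Smirnov's theorem and of its non-sharpness. For $n\ge3$, even the non-strict inequality appears to be new. The order of the excess cannot be improved:

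\begin{theorem}\label{lower}
There is a $c(n)>0$ such that $D_n(k)\ge n-1+c(n)k^2$ for $0<k<1$.
\end{theorem}

\subsection{Distance to a quasiplane}

A {\em $K$-quasiplane} is the image of the hyperplane $\R^{n-1}\times\{0\}$ under a $K$-quasiconformal mapping of $\R^n$. Removing any point from a $K$-quasisphere leaves a M\"obius image of a $K$-quasiplane, and every $K$-quasiplane arises in this way. We deduce Theorem \ref{main} from a scale-invariant estimate:

\begin{theorem}\label{integral}
Given $k_0<1$, there is an $\varepsilon=\varepsilon(n,k_0)>0$ with the following property. If $\Gamma\subset\R^n$ is a $K$-quasiplane with $0<k\le k_0$, and $s=1-(1-\varepsilon)k^2$, then
\begin{equation}\label{eq:aikawa}
\int_{B(z_0,r)}\dist(z,\Gamma)^{-s}\,dz\le C(n,K)\,r^{n-s},\qquad z_0\in\Gamma,\quad r>0.
\end{equation}
\end{theorem}

Indeed, by (\ref{eq:aikawa}), the $t$-neighbourhood of a bounded part of $\Gamma$ has volume $\mathcal O(t^s)$, so this part has Minkowski dimension at most $n-s$.

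\subsection{A sketch of proofs}

Let $\sigma$ be the quasiconformal reflection in $\Gamma$. The length $\delta$ of the vector $v=(z-\sigma(z))/2$ is comparable to $\dist(z,\Gamma)$. We join $\sigma$ to the identity by the maps
\begin{equation}\label{eq:homotopy}
\Phi_\tau(z)=\frac{1+\tau}2\,z+\frac{1-\tau}2\,\sigma(z),\qquad -1\le\tau\le1,
\end{equation}
and test the divergence-free matrix $\adj D\Phi_\tau$ against the vector field $\delta^{-s}v$. For a single $\tau$, the resulting integrand need not have a sign. The main observation is that after averaging in $\tau$ with the weight $(1-\tau^2)^{-s/2}$, it depends on $D\sigma$ only through the characteristic polynomial of $\rho\,D\sigma$, where $\rho$ is the orthogonal reflection in $v^\perp$. Elementary inequalities for singular values then show that the average is positive when $s<1-k^2$. This gives $D_n(k)\le n-1+k^2$, see Sections \ref{sec:homotopy} and \ref{sec:integrals}.

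At $s=1-k^2$, the average vanishes only where $\rho\,D\sigma$ is symmetric with eigenvalues $K,1,\dots,1,1/K$. This is an overdetermined system for $\sigma$. In Section \ref{sec:gap}, we show that neither the system nor its linearization at $K=1$ has local solutions. Hence every Whitney ball contributes a gain of order $k^2$.

\subsection{Rectifiability}

Since the basic inequality is pointwise, it also applies when the dilatation varies. Let $K(t)$ be the essential supremum of $|Df|^n/\det Df$ over the shell $1-t<|x|<1+t$.

\begin{theorem}\label{dini}
Suppose $f$ is a quasiconformal mapping of $\R^n$ with
$$\int_0^1\bigl(K(t)-1\bigr)^2\,\frac{dt}t<\infty.$$
Then $f(\mathbb S^{n-1})$ is $(n-1)$-rectifiable and has finite $\mathcal H^{n-1}$ measure.
\end{theorem}

The planar case is classical, see \cite{ABL}. In space, Badger, Gill, Rohde and Toro \cite{BGRT} proved the theorem with an additional squared logarithm in the integrand.

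\subsection{Related results and open problems}

Quasiconformal reflections were introduced by Ahlfors \cite{Ah}. Our weight has a meaning in hyperbolic space: $\delta\sqrt{1-\tau^2}$ is the height, above $\Phi_\tau(z)$, of the geodesic joining $z$ to $\sigma(z)$. The relation between reflections and such families of geodesics goes back to Epstein \cite{Ep}. Deriving integrability from a null Lagrangian by raising the exponent in small steps is a familiar device, see \cite{IM}. Weighted integrals of signed Jacobians also drive the recent proof of Brennan's conjecture \cite{OAI,BIPS}, where the sign comes from counting critical points. The examples in Theorem \ref{lower} use Thurston's bending construction, see \cite{JM}. Other snowflake-like quasispheres can be found in \cite{DT}.

We do not determine $D_n(k)$, which is unknown even for $n=2$. Three questions suggest themselves:
\begin{enumerate}
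\item Does $(D_n(k)-n+1)/k^2$ have a limit as $k\to0$ when $n\ge3$?
\item Can the constant in Theorem \ref{lower} be chosen independently of $n$?
\item What replaces $n-1+k^2$ for spheres of higher codimension?
\end{enumerate}

\section{Background}

In this section, we collect the properties of the reflection that we need. We use the following standard facts about quasiconformal mappings of $\R^n$, see \cite{GMP,IM}. They form a group, preserve null sets and are locally H\"older continuous. They are differentiable with non-zero Jacobian almost everywhere, and obey the change of variables formula. A $K$-quasiconformal mapping is {\em quasisymmetric}: if $|x-x'|\le t|x-x''|$, then $|f(x)-f(x')|\le C(n,K,t)|f(x)-f(x'')|$. The $K$-quasiconformal mappings which are the identity outside a given ball form a compact family.

We also use the {\em Piola identity}: if $\Phi\in W^{1,n}_{\rm loc}(\R^n,\R^n)$ and $\zeta\in W^{1,n}(\R^n,\R^n)$ has compact support, then
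\begin{equation}\label{eq:piola}
\int_{\R^n}\tr\bigl(\adj D\Phi\cdot D\zeta\bigr)\,dz=0.
\end{equation}

In Sections 2--6, we assume that $K\le K_0=(1+k_0)/(1-k_0)$. Unless we say otherwise, $c$ and $C$ are positive constants which depend only on $n$ and $K_0$.

\subsection{The reflection}

Let $f$ be $K$-quasiconformal and $\Gamma=f(\R^{n-1}\times\{0\})$. Write $x\to\bar x$ for the Euclidean reflection in the hyperplane, and define $\sigma$ by $\sigma(f(x))=f(\bar x)$. It is an orientation-reversing homeomorphism in $W^{1,n}_{\rm loc}$, whose fixed point set is the null set $\Gamma$. Put
$$v=\frac{z-\sigma(z)}2,\qquad\delta=|v|,\qquad\nu=\frac v\delta,\qquad\rho=I-2\,\nu\otimes\nu,$$
$$A=\rho\,D\sigma,\qquad J=\frac{1+|\det D\sigma|}2.$$
The segment $[z,\sigma(z)]$ meets $\Gamma$. On the other hand, $|x-\bar x|\le2|x-x'|$ for every $x'$ in the hyperplane. By quasisymmetry,
\begin{equation}\label{eq:delta}
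\tfrac12\dist(z,\Gamma)\le\delta(z)\le C\dist(z,\Gamma).
\end{equation}
A {\em Whitney ball} is a ball of the form $B(z,\frac12\dist(z,\Gamma))$. If $B$ is a Whitney ball or a ball centered on $\Gamma$, then $\sigma(B)\subset CB$ by (\ref{eq:delta}), and so
\begin{equation}\label{eq:Jmass}
\int_BJ\,dz\le C|B|.
\end{equation}

\subsection{Singular values}

Since $\det A>0$ almost everywhere, we have the polar decomposition $A=\lambda Re^Y$, with $\lambda>0$, $R\in SO(n)$ and $Y$ symmetric and traceless. Note that $J=(1+\lambda^n)/2$. Let $y=(y_1,\dots,y_n)$ be the vector of eigenvalues of $Y$.

\begin{lemma}\label{singular}
Almost everywhere, $y$ is a convex combination of the permutations of $(\log K,0,\dots,0,-\log K)$. In particular, $(1+|D\sigma|)^n\le CJ$.
\end{lemma}

\begin{proof}
Let $F_0$ and $F_1$ be the matrices $Df(x)$ and $Df(\bar x)$, rescaled to have determinant $1$. Then $|F_i|\le K^{1/n}$, so the exterior powers satisfy
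$$|\Lambda^jF_1|\le K^{j/n},\qquad|\Lambda^jF_0^{-1}|=|\Lambda^{n-j}F_0|\le K^{(n-j)/n}.$$
By the chain rule, $|\Lambda^je^Y|\le K$ for every $j$. Thus the positive entries of $y$ add up to at most $\log K$. As $\sum y_i=0$, the lemma follows.
\end{proof}

\begin{remark}
The lemma, and therefore the upper bound in Theorem \ref{main}, also holds if $K$ is the inner dilatation of $f$, that is, if $|F_i^{-1}|\le K^{1/n}$.
\end{remark}

\section{Averaging along the homotopy}\label{sec:homotopy}

This section consists of linear algebra at a fixed point $z\notin\Gamma$. With $\Phi_\tau$ as in (\ref{eq:homotopy}), consider three polynomials in $\tau$:
$$\Delta(\tau)=\det D\Phi_\tau,\qquad q(\tau)=\bigl\langle Dv\,(\adj D\Phi_\tau)\,\nu,\,\nu\bigr\rangle,$$
$$P(\tau)=\det\Bigl(\frac{1+\tau}2\,I+\frac{1-\tau}2\,A\Bigr).$$
Since $\partial_\tau\Phi_\tau=v$ and $\nabla\delta=(Dv)^T\nu$, we have
\begin{equation}\label{eq:integrand}
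\tr\bigl(\adj D\Phi_\tau\cdot D(\delta^{-s}v)\bigr)=\delta^{-s}\bigl(\Delta'(\tau)-s\,q(\tau)\bigr).
\end{equation}
By Lemma \ref{singular}, $|\Delta'|$, $|q|$ and $|\adj D\Phi_\tau|$ are at most $CJ$ on $[-1,1]$. For $0\le s\le1$, let $\pi_s$ be the probability measure on $(-1,1)$ proportional to $(1-\tau^2)^{-s/2}d\tau$, and set
$$E_s=\int(\Delta'-s\,q)\,d\pi_s.$$

\subsection{An identity}

\begin{lemma}\label{identity}
Let $P_\ev(\tau)=(P(\tau)+P(-\tau))/2$. Then
$$E_s=(1-s)J-s\int\frac{P_\ev(\tau)-J}{1-\tau^2}\,d\pi_s.$$
\end{lemma}

\begin{proof}
Put $\alpha=\langle(\adj D\Phi_\tau)\nu,\nu\rangle$. Multiplying the matrix in the definition of $P$ on the left by $\rho$ gives $D\Phi_\tau-(1+\tau)\,\nu\otimes\nu$. Hence $-P=\Delta-(1+\tau)\alpha$. From $(1-\tau)Dv=I-D\Phi_\tau$, we get $(1-\tau)q=\alpha-\Delta$. Eliminating $\alpha$,
\begin{equation}\label{eq:qP}
(1-\tau^2)\,q=P-\tau\Delta.
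\end{equation}
We have $\Delta(1)=1$ and $\Delta(-1)=\det D\sigma=1-2J$. Therefore,
$$\Delta=1-J+\tau J+(1-\tau^2)\,g(\tau)$$
for some polynomial $g$. Integration by parts shows that
$$\int\Delta'\,d\pi_s=J-s\int\tau g\,d\pi_s,$$
while taking the even part of (\ref{eq:qP}) gives
$$\int q\,d\pi_s=\int\frac{P_\ev-\tau^2J}{1-\tau^2}\,d\pi_s-\int\tau g\,d\pi_s.$$
The terms with $g$ cancel in $E_s$, which leaves the stated formula.
\end{proof}

\subsection{Positivity}

Let $\mathcal S_K$ be the set of symmetric matrices with eigenvalues $K,1,\dots,1,1/K$.

\begin{lemma}\label{positivity}
Suppose the conclusion of Lemma \ref{singular} holds at $z$.

{\em (i)} For $0\le s\le1$,
$$E_s\ge\Bigl(1-\frac s{1-k^2}\Bigr)J.$$

{\em (ii)} For $s=1-k^2$, we have $E_s\ge c\,\dist(A,\mathcal S_K)^2$.
\end{lemma}

\begin{proof}
(i) Write $a=(1+\tau)/2$, $b=(1-\tau)/2$ and $\kappa=\frac{(K-1)^2}{4K}=\frac{k^2}{1-k^2}$. We claim that
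\begin{align}
P(\tau)&\le\prod_i(a+b\lambda e^{y_i})\label{eq:step1}\\
&\le(a+b\lambda)^n+\kappa(1-\tau^2)\,\lambda(a+b\lambda)^{n-2}\label{eq:step2}\\
&\le a+b\lambda^n+\kappa(1-\tau^2)(a\lambda+b\lambda^{n-1}).\label{eq:step3}
\end{align}
For (\ref{eq:step1}), expand $P=\sum_ja^{n-j}b^j\tr\Lambda^jA$ and bound each trace by the sum of the singular values of $\Lambda^jA$. The function $F(y)=\sum\log(a+b\lambda e^{y_i})$ is convex and symmetric, so the product is at most
$$(a+b\lambda K)(a+b\lambda)^{n-2}(a+b\lambda/K),$$
which equals the right side of (\ref{eq:step2}). Finally, (\ref{eq:step3}) is Jensen's inequality.

Changing the sign of $\tau$ exchanges $a$ and $b$. Since $\lambda+\lambda^{n-1}\le1+\lambda^n$, we obtain
$$P_\ev\le J+\kappa(1-\tau^2)J.$$
By Lemma \ref{identity}, $E_s\ge(1-s-s\kappa)J$, as desired.

(ii) Now $1-s=s\kappa$. The argument above shows that $E_s$ is at least $s$ times the $\pi_s$-integral of the total loss in (\ref{eq:step1})--(\ref{eq:step3}). We estimate this loss for $|\tau|\le1/2$. In (\ref{eq:step3}), we lose at least $c(\lambda-1)^2$. This suffices if $\lambda\notin[1/2,2]$, so assume that $\lambda\in[1/2,2]$. The term $j=1$ in (\ref{eq:step1}) loses
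$$a^{n-1}b\,\lambda\tr\bigl((I-R)e^Y\bigr)=\tfrac12a^{n-1}b\,\lambda\tr\bigl((I-R)^T(I-R)e^Y\bigr)\ge c|R-I|^2.$$
Write $y=\sum p_my^{(m)}$ as a convex combination of the vectors from Lemma \ref{singular}. Since $F$ is uniformly convex on their convex hull, (\ref{eq:step2}) loses at least
$$c\sum p_m|y-y^{(m)}|^2\ge c\,\dist(e^Y,\mathcal S_K)^2.$$
Adding the three losses completes the proof.
\end{proof}

\section{Estimating the integrals}\label{sec:integrals}

In this section, we show that $D_n(k)\le n-1+k^2$. We normalize so that $0\in\Gamma$, and put
$$\eta(z)=(1+|z|)^{-n-1},\qquad I(s)=\int_{\R^n}\delta^{-s}J\eta\,dz,\qquad0\le s\le1.$$
By (\ref{eq:Jmass}), $I(0)\le C$. If $I(s)$ is finite, then so is $I(s')$ for $s'\le s$. Let $s^*$ be the supremum of the exponents $s\in[0,1]$ with $I(s)<\infty$.

\begin{lemma}\label{caccioppoli}
Suppose $0\le s_1\le s\le s_2\le1$ and $I(s_1)<\infty$. For $L\ge1$, let $w=\min(\delta^{-s_2},L\delta^{-s_1})$. Then
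\begin{equation}\label{eq:cacc}
\int wE_s\,\eta\,dz\le C+C(s_2-s_1)\int wJ\eta\,dz<\infty.
\end{equation}
\end{lemma}

\begin{proof}
Since $\delta\le C|z|$, we have $w|v|\le\delta^{1-s_2}\le C(1+|z|)$. Fix a smooth compactly supported function $\chi$ which equals $1$ near the origin. For large $M$, we apply (\ref{eq:piola}) with
$$\Phi=\Phi_\tau,\qquad\zeta=\chi(z/M)\,\eta\,\min(w,M)\,v,$$
and integrate with respect to $\pi_s$. The terms where the derivative falls on $\chi(z/M)\eta$ are pointwise at most $CJ\eta$, so they contribute at most $C$. The remaining term is dominated by the integrable function $CwJ\eta$. Letting $M\to\infty$ and using (\ref{eq:integrand}), we arrive at
$$\biggl|\int w\,\eta\int\bigl(\Delta'-s(z)\,q\bigr)\,d\pi_s\,dz\biggr|\le C,$$
where $s(z)\in\{s_1,s_2\}$ is the exponent for which the minimum in $w$ is attained. Replacing $s(z)$ by $s$ changes the inner integral by at most $C(s_2-s_1)J$.
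\end{proof}

\begin{lemma}\label{nonstrict}
We have $s^*\ge1-k^2$. Consequently, $D_n(k)\le n-1+k^2$.
\end{lemma}

\begin{proof}
Otherwise, Lemma \ref{positivity}(i) gives $E_{s^*}\ge\theta J$ for some $\theta>0$. Choose $s_1\le s^*<s_2\le1$ with $I(s_1)<\infty$, so close to each other that $C(s_2-s_1)\le\theta/2$. If $s^*=0$, we take $s_1=0$. By (\ref{eq:cacc}),
$$\int wJ\eta\,dz\le2C/\theta.$$
Letting $L\to\infty$ shows that $I(s_2)<\infty$, which contradicts the definition of $s^*$.
\end{proof}

\section{Gap Lemma}\label{sec:gap}

In this section, we show that $A$ cannot stay close to $\mathcal S_K$ throughout a ball, and deduce Theorem \ref{integral}. The definitions of $\delta$, $\nu$, $\rho$ and $A$ make sense for any map $\sigma$ without fixed points.

\begin{lemma}\label{gap}
Let $1<K\le K_0$ and let $B$ be a ball of radius $1$. If $\sigma\in W^{1,2}(B,\R^n)$ satisfies $1/C_0\le\delta\le C_0$, then
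$$\int_B\dist(A,\mathcal S_K)^2\,dz\ge c(n,K_0,C_0)\,\log^2K.$$
\end{lemma}

\subsection{Hessians of rank two}

We first record an identity for smooth functions. Subscripts on $u$, $g$ and $h$ denote partial derivatives.

\begin{lemma}\label{hessian}
Suppose $u$ is smooth on an open set, and $D^2u$ has eigenvalues
$$\mu_1=-Kg,\qquad\mu_2=g,\qquad\mu_3=\dots=\mu_n=0,$$
where $g>0$ is a smooth function and $K\ge1$ is a constant. At a given point, choose orthonormal coordinates in which $D^2u=\operatorname{diag}(\mu_1,\dots,\mu_n)$. If $g\,g_{aa}=2g_a^2$ there for all $a\ge3$, then
\begin{equation}\label{eq:gauss}
g_{11}+Kg_{22}=\frac{2\,(g_1^2+K^2g_2^2)}{(1+K)\,g}.
\end{equation}
\end{lemma}

\begin{proof}
The eigenvalues $\mu_1$ and $\mu_2$ are simple. At the given point, the usual perturbation formulas read
\begin{equation}\label{eq:perturb}
\partial_m\mu_i=u_{iim},\qquad\partial_m^2\mu_i=u_{iimm}+2\sum_{j\ne i}\frac{u_{ijm}^2}{\mu_i-\mu_j},\qquad i=1,2.
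\end{equation}
Since $D^2u$ has rank two, the Schur complement of its upper $2\times2$ block vanishes identically. Differentiating it once and twice, we get
\begin{equation}\label{eq:schur}
u_{abm}=0,\qquad u_{aa11}=\frac{2u_{11a}^2}{\mu_1}+\frac{2u_{12a}^2}{\mu_2},\qquad a,b\ge3.
\end{equation}
Substituting into (\ref{eq:perturb}) with $i=1$ and $m=a$ gives
$$\partial_a^2\mu_1-\frac{2(\partial_a\mu_1)^2}{\mu_1}=\frac{2\mu_1\,u_{12a}^2}{\mu_2(\mu_1-\mu_2)}.$$
The left side is zero by assumption, so $u_{12a}=0$ for all $a\ge3$. We can now compute $u_{1122}$ from (\ref{eq:perturb}) in two ways, with $(i,m)=(1,2)$ and with $(i,m)=(2,1)$:
$$-Kg_{22}+\frac{2g_1^2}{(1+K)g}=u_{1122}=g_{11}-\frac{2K^2g_2^2}{(1+K)g}.\qedhere$$
\end{proof}

\subsection{A compactness argument}

We will use the following fact: if a sequence of $W^{1,2}$ vector fields converges in $L^2(B)$, together with their divergences and curls, then it converges in $W^{1,2}_{\rm loc}(B)$. It follows from Plancherel's theorem after multiplying by a cutoff function.

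\begin{proof}[Proof of Lemma \ref{gap}]
The vector field $\xi=\dfrac{z-\sigma}{|z-\sigma|^2}=\dfrac\nu{2\delta}$ is bounded, bounded away from zero, and satisfies
\begin{equation}\label{eq:xi}
D\xi=|\xi|^2\rho\,(I-D\sigma)=-2\,\xi\otimes\xi+|\xi|^2(I-A).
\end{equation}
Suppose the lemma fails. Then there are maps $\sigma_j$ and numbers $K_j\to K\ge1$ such that $\dist(A_j,\mathcal S_{K_j})$ has $L^2$ norm $o(\ell_j)$, where $\ell_j=\log K_j$. We pass to subsequences as needed.

\medskip
{\em Case 1: $K>1$.} The fields $\xi_j$ are bounded in $W^{1,2}$, so they converge in $L^2$ and almost everywhere to a field $\xi$. By (\ref{eq:xi}), their curls tend to $0$ and their divergences tend to $-(K+1/K)|\xi|^2$ in $L^2$. Hence the convergence takes place in $W^{1,2}_{\rm loc}$, and $\xi$ satisfies (\ref{eq:xi}) with $A\in\mathcal S_K$ almost everywhere.

Write $\xi=\nabla\phi$. Then $e^{(K+1/K)\phi}$ is harmonic, so $\phi$ is smooth. For $u=e^{2\phi}$, equation (\ref{eq:xi}) becomes
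$$D^2u=h\,(I-A),\qquad\text{where }2uh=|\nabla u|^2>0.$$
This is the setting of Lemma \ref{hessian}, with $g=(1-1/K)h$. In the coordinates of that lemma, $A$ is diagonal with entries $(\alpha_1,\dots,\alpha_n)=(K,1/K,1,\dots,1)$. By (\ref{eq:perturb}) and (\ref{eq:schur}), $u_{iim}=(1-\alpha_i)h_m$ for all $i$ and $m$. Differentiating $2uh=|\nabla u|^2$ once and twice in the $i$-th direction, we find
$$u\,h_i=-\alpha_ih\,u_i,\qquad h_{ii}=\frac{2h_i^2}{\alpha_ih}+\frac{1-\alpha_i}u\bigl(\nabla u\cdot\nabla h-\alpha_ih^2\bigr).$$
For $i\ge3$, this is the hypothesis of Lemma \ref{hessian}, so (\ref{eq:gauss}) holds with $h$ in place of $g$. For $i=1,2$, it gives
$$h_{11}+Kh_{22}=\frac2h\Bigl(\frac{h_1^2}K+K^2h_2^2\Bigr)+\Bigl(1-\frac1K\Bigr)(K^2-1)\,\frac{h^2}u.$$
The right side is strictly greater than that of (\ref{eq:gauss}), a contradiction.

\medskip
{\em Case 2: $K=1$.} Put $N_j=(I-A_j)/\ell_j$. The distance from $N_j$ to the set $\mathcal N$ of symmetric matrices with eigenvalues $-1,1,0,\dots,0$ tends to zero in $L^2$. In general,
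$$D\nu=\frac1{2\delta}(I-\nu\otimes\nu)(I-A),\qquad\nabla\delta=\frac{\nu+A^T\nu}2.$$
By the Poincar\'e inequality, there are affine functions $p_j$ with $|\nabla p_j|=1$ such that $\nu_j-\nabla p_j$ and $\delta_j-p_j$ are $\mathcal O(\ell_j)$ in $L^2$. We may assume that $p_j\to p$, where $p\ge1/C_0$ on $B$.

The field $\xi_j^0=\nabla p_j/(2p_j)$ satisfies (\ref{eq:xi}) with $A=I$. Thus the fields $\zeta_j=(\xi_j-\xi_j^0)/\ell_j$ are bounded in $L^2$ and satisfy
$$D\zeta_j=-2\,(\zeta_j\otimes\xi_j+\xi_j^0\otimes\zeta_j)+|\xi_j|^2N_j.$$
In particular, they are bounded in $W^{1,2}$, and so converge in $L^2$ to a field $\zeta$. The traces and the antisymmetric parts of $N_j$ tend to zero in $L^2$. As in Case 1, the convergence takes place in $W^{1,2}_{\rm loc}$, and
$$D\zeta=-\frac{\zeta\otimes\nabla p+\nabla p\otimes\zeta}p+\frac N{4p^2},\qquad N\in\mathcal N\text{ almost everywhere}.$$
Hence $\zeta=\nabla\phi$ for some $\phi$, and $u=p\phi$ satisfies $D^2u=N/(4p)$. The function $u$ is harmonic, hence smooth.

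We apply Lemma \ref{hessian} with $K=1$ and $g=1/(4p)$. Here, $g\,g_{ii}=2g_i^2$ in every direction, so (\ref{eq:gauss}) forces $g_1=g_2=0$. In other words, the constant vector $\nabla p$ lies in the kernel of $D^2u$ at every point. Then $D^2u$ is constant in the direction of $\nabla p$, which is impossible as $|D^2u|=1/(4p)$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{integral}]
By scale invariance, we may assume that $z_0=0$ and $r=1$. Let $s_0=1-k^2$, so that $E_{s_0}\ge0$. In view of (\ref{eq:delta}), Lemma \ref{gap} applies to any Whitney ball $B$ after rescaling. Together with Lemma \ref{positivity}(ii) and (\ref{eq:Jmass}), it gives
$$\int_BE_{s_0}\,dz\ge ck^2\int_BJ\,dz.$$
Let $w$ be the weight of Lemma \ref{caccioppoli} with $s_1=s_0-\varepsilon k^2$ and $s_2=s_0+\varepsilon k^2$, where $\varepsilon\le1-k_0^2$. By Lemma \ref{nonstrict}, $I(s_1)<\infty$. On each Whitney ball, $w\eta$ is comparable to a constant, uniformly in $L$. Summing over a cover of $\R^n\setminus\Gamma$ by Whitney balls with bounded overlap, and using (\ref{eq:cacc}), we get
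$$ck^2\int wJ\eta\,dz\le\int wE_{s_0}\,\eta\,dz\le C+C\varepsilon k^2\int wJ\eta\,dz.$$
If $\varepsilon=\varepsilon(n,k_0)$ is small, the last term can be absorbed. Letting $L\to\infty$ shows that $I(s_2)\le C/k^2$. By (\ref{eq:delta}), this implies (\ref{eq:aikawa}).
\end{proof}

\section{Asymptotically conformal quasispheres}

In this section, we prove Theorem \ref{dini}. Constants may now depend on $f$.

After M\"obius changes of coordinates, we may work with a quasiplane $\Gamma\ni0$. Lemmas \ref{singular} and \ref{positivity}(i) hold at $z=f(x)$ with $K$ replaced by the larger of the dilatations of $f$ at $x$ and $\bar x$. If $k(z)$ is the corresponding value of $k$, then
\begin{equation}\label{eq:variable}
E_s\ge\bigl(1-s-Ck(z)^2\bigr)J.
\end{equation}
Let $\omega_j$ be the essential supremum of $k(z)^2$ over the set where $\delta\le\exp(-2^j)$. In the original coordinates, $f^{-1}$ is H\"older continuous near the quasisphere, so $k(z)\le K(C\delta(z)^\gamma)-1$ for some $\gamma>0$ when $\delta(z)$ is small. The Dini condition therefore gives
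$$\sum_j2^j\omega_j<\infty.$$

We first observe that $s^*=1$. Otherwise, by (\ref{eq:variable}), $E_{s^*}\ge\theta J$ on some set $\{\delta<\delta_0\}$, with $\theta>0$. The complement of this set contributes a bounded amount to both sides of (\ref{eq:cacc}), uniformly in $L$, and the proof of Lemma \ref{nonstrict} leads to a contradiction.

Thus $\Theta(s)=\sup_{s'\le s}(1-s')I(s')$ is finite for $s<1$. Lemma \ref{caccioppoli} with $s_1=s_2=s$ and (\ref{eq:variable}) show that
\begin{equation}\label{eq:abel}
(1-s)I(s)\le C+C\int k(z)^2\,\delta^{-s}J\eta\,dz.
\end{equation}
For $T\ge1$, put $s'=\min(s,1-1/T)$. Then
$$\int_{\delta>e^{-T}}\delta^{-s}J\eta\,dz\le e\,I(s')\le e\,T\,\Theta(s).$$
Hence the set $\{\delta\le\exp(-2^{j_0})\}$ contributes at most $C\,\Theta(s)\sum_{j\ge j_0}2^j\omega_j$ to (\ref{eq:abel}). For large $j_0$, we get $\Theta(s)\le C(j_0)+\Theta(s)/2$. In other words, $(1-s)I(s)$ stays bounded as $s\to1$.

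Let $V(t)$ be the volume of the part of the $t$-neighbourhood of $\Gamma$ that lies in a fixed ball. Since $I(s)\ge c\,s\int_0^1t^{-s-1}V(t)\,dt$, we must have $\liminf_{t\to0}V(t)/t<\infty$. It follows that $\mathcal H^{n-1}$ is locally finite on $\Gamma$. Two choices of coordinates cover the quasisphere, so its measure is finite.

By quasisymmetry, every small ball centered on the quasisphere contains balls of comparable radius on both of its sides. The quasisphere is therefore the measure-theoretic boundary of the domain that it encloses. A measure-theoretic boundary of finite $\mathcal H^{n-1}$ measure is rectifiable, by the theorems of Federer and De Giorgi \cite[Chapter 5]{EG}. This proves Theorem \ref{dini}.

\section{Bending}

In this section, we prove Theorem \ref{lower}. Since $D_n$ is non-decreasing, it is enough to consider small $k$. All constants depend only on $n$.

\subsection{A single bending}

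Let $B$ be a ball centered on the hyperplane $H=\R^{n-1}\times\{0\}$. We call $\partial B\cap H$ the {\em rim} of $B$. The ball is foliated by spherical caps which span the rim and meet the disk $B\cap H$ at an angle $\vartheta\in(-\pi/2,\pi/2)$. Let $R_t$ be the M\"obius transformation which fixes the rim pointwise and adds $t$ to $\vartheta$. Let $\chi(\vartheta)$ be $1$ for $|\vartheta|\le\pi/4$, and decrease linearly to $0$ at $|\vartheta|=\pi/2$. For small $t>0$, a {\em bending} of $B$ is one of the two maps
$$\beta(x)=R_{\pm t\chi(\vartheta(x))}(x),\qquad x\in B,$$
extended by the identity outside $B$. The vector field which generates $R_t$ has length $1/|\nabla\vartheta|$, so $D\beta=I+\mathcal O(t)$. Moreover, $\beta(B)=B$, and $\beta$ is locally M\"obius outside the closure $W$ of the set $\{\pi/4\le|\vartheta|<\pi/2\}$. Each point $x\in W$ is within distance $3|x_n|$ of the rim.

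\subsection{Iteration}

Fix a large integer $m=m(n)$ and put $L=m^3$. The {\em cubes of generation $j\ge0$} are those obtained by dividing $[0,1]^{n-1}\subset H$ into cubes of side $L^{-j}$. In each such cube $Q$, we choose a point at distance at least $L^{-j}/m$ from $\partial Q$ and from all rims of earlier generations. Let $B_Q$ be the ball of radius $L^{-j}/m^2$ about this point. By induction, a ball of generation $i<j$ has radius at least $mL^{-j}$, and lies at distance at least $\frac12m^2L^{-j}$ from all other rims of generation at most $i$. In particular, at most one earlier rim comes within $L^{-j}$ of $Q$, so the choice is possible.

Let $\beta_j$ bend all balls of generation $j$, with signs to be specified, and put $f_j=\beta_0\circ\dots\circ\beta_{j-1}$. The enlarged ball $\frac m4B_Q$ misses the sets $W$ of earlier generations. By induction, $f_j$ is locally M\"obius outside these sets, and hence is a M\"obius map on $\frac m4B_Q$. Therefore, the dilatations do not accumulate, and the maps $f_j$ converge to a $K$-quasiconformal mapping $f$ with $K=1+\mathcal O(t)$. It agrees with $f_j$ on $\{|x_n|\ge L^{-j}\}$.

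We claim that on a cube $Q$ of generation $j$, the map $f_j$ is uniformly bi-Lipschitz up to a scale factor. Let $U$ be the ball of radius $10\sqrt n\,L^{-j}$ concentric with $Q$. If $U$ meets no earlier set $W$, then $f_j$ is a M\"obius map without a pole in $U$, and the claim is clear. Otherwise, $U$ meets the set $W$ of a ball $B$ of generation $i<j$. Then $U\subset2B$, and $U$ misses all other balls of generations $i,\dots,j-1$. On $U$, the map $f_j$ is the bending of $B$ followed by $f_i$. As $f_i$ is M\"obius on $\frac m4B$, the claim follows.

The set $f_j(B_Q\cap H)$ is a spherical cap which makes an angle $\vartheta_0=\mathcal O(1/m)$ with its flat base. We choose the sign of the bending so that the corresponding cap for $f_{j+1}$, which has the same base, makes the angle $\vartheta_0+t$. A cap of angle $\vartheta<\pi/2$ over the unit disk has area
$$\int_{|x|<1}(1-|x|^2\sin^2\vartheta)^{-1/2}\,dx,$$
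so the area grows by a factor of at least $1+ct^2$. By the claim, the cap carries a definite fraction of the area of $f_j(Q)$, and the latter is comparable to $d_Q^{\,n-1}$, where $d_Q=\diam f_j(Q)$. Summing over the cubes of generation $j$, we obtain
$$\sum_Qd_Q^{\,n-1}\ge c\,(1+ct^2)^j.$$
Each $\beta_i$ is $2$-bi-Lipschitz, so $d_Q\ge(2L)^{-j}$.

The sets $f(Q\times[L^{-j},2L^{-j}])$ have disjoint interiors and lie in a bounded region. By the quasisymmetry of $f$ and $f_j$, each has volume at least $c\,d_Q^{\,n}$ and lies within $Cd_Q$ of $\Gamma=f(H)$. For $0<s<1$, the integral of $\dist(z,\Gamma)^{-s}$ over their union is therefore at least
$$c\sum_j\sum_Qd_Q^{\,n-s}\ge c\sum_j(1+ct^2)^j(2L)^{-j(1-s)}.$$
This diverges when $1-s=c't^2$ with $c'$ small. Hence a bounded part of $\Gamma$ has upper Minkowski dimension at least $n-1+c't^2$. Since $k=\mathcal O(t)$, Theorem \ref{lower} follows.

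\end{document}
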